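\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem*{thm*}{Theorem}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\omf}{\mf_{\cO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\title{Arbitrarily close blocks that are not Morita equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $n$ we construct $2$-blocks of finite groups, with isomorphic defect groups, that are isomorphic modulo $2^n$ but not Morita equivalent, or even derived equivalent, over $\cO$. The number of such blocks with a given reduction is not bounded by any polynomial in the order of the defect group. We also construct blocks of any prescribed $\cO$-Morita Frobenius number that are isomorphic modulo $2^n$ to all of their Galois conjugates. In particular, these have Morita Frobenius number one over $k$.
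\end{abstract}

\section{Introduction}

Let $l$ be a prime and $\cO$ a complete discrete valuation ring, with field of fractions $K$ of characteristic zero and algebraically closed residue field $k$ of characteristic $l$. We take $K$ to contain enough roots of unity for all the groups in question. A block $b$ of a finite group over $\cO$ is the inverse limit of the $\cO/l^n\cO$-algebras $b/l^nb$, and each of these determines the block $\overline{b}:=k\otimes_{\cO}b$. We are concerned with how much of this system is needed to recover $b$.

\begin{defi}
Let $n\in\N$. Blocks $b$ and $b'$ are \emph{isomorphic modulo $l^n$} if $b/l^nb\cong b'/l^nb'$ as $\cO/l^n\cO$-algebras. \emph{Morita equivalence modulo $l^n$} is defined in the same way.
\end{defi}

\begin{que}\label{que:lift}
Let $b$ and $b'$ be blocks with isomorphic defect groups. If $\overline{b}$ and $\overline{b'}$ are Morita equivalent, must $b$ and $b'$ be Morita equivalent? Failing that, is there an $n$, depending only on $l$, such that a Morita equivalence modulo $l^n$ suffices?
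\end{que}

The first part is a long-standing problem, recorded for example by Holm, Kessar and Linckelmann~\cite{hkl} and by Livesey~\cite{li}. The answer is positive for cyclic and Klein four defect groups, and there are positive results for further tame blocks in~\cite{hkl,ei12,ei16}. Garc\'ia-Lucas, Margolis and del R\'io~\cite{gmr} found non-isomorphic $2$-groups with isomorphic group algebras over $\F_2$, which is the reason for the hypothesis on defect groups. Margolis and Sakurai~\cite{ms} showed that these groups are already distinguished by their group rings over $\Z/4\Z$.

Question~\ref{que:lift} is closely tied to the rationality of blocks. Raising coefficients to the power $l^j$ permutes the blocks of $kH$, for a finite group $H$, and hence those of $\cO H$. Write $b^{(l^j)}$ for the image of $b$. Following Kessar~\cite{ke}, the \emph{Morita Frobenius number} $\mf(\overline{b})$ is the least $j\in\N$ for which $b$ and $b^{(l^j)}$ are Morita equivalent over $k$. Asking instead for an equivalence over $\cO$ gives the \emph{$\cO$-Morita Frobenius number} $\omf(b)$. By~\cite{ke} and~\cite{eel}, Donovan's conjecture over either ring amounts to bounding the Cartan invariants and the relevant one of these numbers in terms of the defect group. (Proofs of both forms of the conjecture have recently been announced in~\cite{oai1,oai2}. We make no use of them.)

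Benson and Kessar~\cite{bk} gave the first blocks with $\mf(\overline{b})>1$. Livesey~\cite{li} proved that $\omf$ takes every value in $\N$ and, since no counterexample to the first part of Question~\ref{que:lift} was known, predicted that $\mf$ is unbounded too. Eisele and Livesey~\cite{el} confirmed this by a separate calculation over $k$. Neither paper decides whether the two numbers always coincide.

We answer both parts of Question~\ref{que:lift} in the negative (see Theorem~\ref{thm:main}).

\begin{thm*}
Let $l=2$ and $n\in\N$.
\begin{enumerate}
\item For every $r\in\N$ there is a family of principal blocks with defect group $(D_8\times C_{2^{n+1}})^r$, indexed by the equivalence classes of binary linear codes of length $r$, whose members are isomorphic modulo $2^n$ but have pairwise non-isomorphic centres over $\cO$.
\item For every $m\in\N$ there is a block $b$ with $\omf(b)=m$ that is isomorphic modulo $2^n$ to $b^{(2^j)}$ for all $j$. In particular, $\mf(\overline{b})=1$.
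\end{enumerate}
\end{thm*}

The smallest example in part (1) consists of the principal $2$-blocks of $A_6\times C_4$ and $A_6\rtimes C_4$, where a generator of $C_4$ acts as a transposition. As their centres differ, no two blocks in part (1) are derived equivalent over $\cO$ or perfectly isometric. There are at least $2^{\lfloor r^2/4\rfloor}/r!$ classes of codes of length $r$, and the blocks have defect $d=r(n+4)$. So, for fixed $n$, the number of Morita equivalence classes of blocks with a single reduction modulo $2^n$ can grow exponentially in $d^2$. The Galois conjugates in part (2) are isomorphic as rings and have the same fusion system. Adding these two conditions to Question~\ref{que:lift} therefore does not change the answer.

The examples are almost as close together as is possible. For $r=1$ they have defect $d=n+4$ and are isomorphic modulo $2^{d-4}$. On the other hand, by Proposition~\ref{prop:bound}, two $2$-blocks of defect $d$ that are Morita equivalent modulo $2^{d+2}$ are Morita equivalent over $\cO$.

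The construction rests on the sum $T$ of the transpositions in $S_6$. This is a central unit of the principal $2$-block. It has finite order modulo each power of $2$, and so can be used to untwist an extension of $A_6$ to any prescribed precision. Over $\cO$, the twist can still be read off from congruences modulo $8$ between central characters. The use of central units supported on a non-trivial coset goes back to Dade~\cite{da}, and Koshitani and K\"ulshammer~\cite{kk} used such units to split blocks as tensor products over $k$. For part (2) we combine this with a variant of the groups of~\cite{li}, and we follow~\cite{li} in applying Weiss' theorem to them.

Our examples are confined to $l=2$ and to non-abelian defect groups. A transposition induces an outer automorphism of $A_6$ that centralises a Sylow $2$-subgroup. For odd $l$, a group $G$ with $O_{l'}(G)=1$ has no outer automorphism of $l$-power order centralising a Sylow $l$-subgroup~\cite{ggln}, and we do not know whether the theorem has an analogue for such $l$.

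We use the following notation. For a block $b$ of $\cO H$, we write $e_b$ for its identity, $J(b)$ for its Jacobson radical, and $\Irr(b)$ and $\IBr(b)$ for its irreducible ordinary and Brauer characters. Each $\chi\in\Irr(b)$ has a central idempotent $e_\chi\in KH$ and a central character $\omega_\chi:Z(b)\to\cO$. If $L\lhd H$, then $b^L$ is the centraliser of $L$ in $b$, and $\Irr(b,\mu)$ is the set of characters in $b$ lying over $\mu\in\Irr(L)$. Unless stated otherwise, equivalences and isomorphisms are $\cO$-linear.

In \S\ref{sec:prelim} we prove two general results on Morita equivalences. The blocks $B(c,\eps)$ are defined in \S\ref{sec:def}, where we also determine them modulo $2^n$. In \S\ref{sec:centres} we recover information about $\eps$ from their centres, and in \S\ref{sec:main} we complete the proof of the theorem.

\section{Morita equivalences between blocks}\label{sec:prelim}

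In this section $l$ is arbitrary. Let $M$ be a $b$-$b'$-bimodule inducing a Morita equivalence between two blocks. It determines a bijection $\sigma:\Irr(b)\to\Irr(b')$ preserving decomposition numbers, and an isomorphism $Z(b)\to Z(b')$ whose $K$-linear extension sends $e_\chi$ to $e_{\sigma(\chi)}$. If $f$ is a sum of some of the $e_\chi$, and $f'$ is its image, then $fM=Mf'$ induces a Morita equivalence between the orders $bf$ and $b'f'$.

That an order in a separable algebra is determined by a sufficiently large quotient is a theorem of Higman~\cite{hi}, based on a method of Maranda. The following explicit version is needed only to show that our examples are close to optimal.

\begin{prop}\label{prop:bound}
Let $b$ and $b'$ be blocks, where $b$ has defect $d$, and let $N$ be an integer with $N>d+1/(l-1)$. If $b$ and $b'$ are Morita equivalent modulo $l^N$, then they are Morita equivalent.
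\end{prop}

\begin{proof}
The basic orders $\Lambda$ and $\Lambda'$ of $b$ and $b'$ are isomorphic modulo $l^N$. We may therefore view them as one $\cO$-lattice $V$ with two multiplications $\mu$ and $\mu'=\mu+l^N\xi$. Associativity shows that $\xi$ is a Hochschild $2$-cocycle of $\Lambda$ modulo $l^N$. If $b$ is a block of $\cO H$, then
\[
HH^2(\Lambda,\Lambda/l^N\Lambda)\cong H^2(H,b/l^Nb),
\]
with $H$ acting by conjugation. This is annihilated by $l^d$, since $b/l^Nb$ is projective relative to a defect group.

The group $\Aut_{\cO}(V)$ acts on bilinear maps $\nu:V\times V\to V$ by transport of structure, and the associated action of its Lie algebra is
\[
(Y\cdot\nu)(u,v)=Y\nu(u,v)-\nu(Yu,v)-\nu(u,Yv).
\]
Up to sign, $Y\cdot\mu$ is the coboundary of $Y$. Hence there is $Y\in l^{N-d}\End_{\cO}(V)$ with $Y\cdot\mu\equiv l^N\xi$ modulo $l^{2N-d}$. The $l$-adic valuation of $i!$ is at most $(i-1)/(l-1)$, so $g:=\exp(Y)$ converges and is congruent to $1$ modulo $l^{N-d}$. Applying $Y$ to $\mu$ a total of $i$ times gives a multiple of $l^{N+(i-1)(N-d)}$. For $i\geq2$ this remains a multiple of $l^{N+1}$ after division by $i!$. Thus
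\[
g\cdot\mu\equiv\mu+Y\cdot\mu\equiv\mu'\pmod{l^{N+1}}.
\]
Replace $\mu'$ by $g^{-1}\cdot\mu'$ and $N$ by $N+1$, and repeat. The product of the resulting automorphisms converges to an isomorphism $\Lambda\to\Lambda'$.
\end{proof}

We shall use Weiss' theorem~\cite{we} in the form given in~\cite[Theorem 1.2]{msz}: if $P$ is a finite $l$-group, $N\lhd P$ and $U$ is an $\cO P$-lattice that is free over $\cO N$ and whose $N$-fixed points form a permutation $\cO P$-module, then $U$ is a permutation module. The next result should be compared with~\cite[Proposition 2.2]{li}.

\begin{prop}\label{prop:weiss}
Let $L$ be a normal $l$-subgroup of a finite group $H$. Let $c$ and $c'$ be blocks of $\cO H$ of equal $\cO$-rank, with $(c')^L$ local. Suppose that a Morita equivalence between them induces a bijection $\sigma$ taking $\Irr(c,1_L)$ onto $\Irr(c',1_L)$. Then $\sigma$ is induced by an isomorphism $\Phi:c\to c'$ for which there is $\gamma\in\Aut(L)$ with $\Phi(ue_c)=\gamma(u)e_{c'}$ for all $u\in L$.
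\end{prop}

\begin{proof}
Let $M$ induce the equivalence and let $S$ be a Sylow $l$-subgroup of $H$. View $M$ as an $\cO(L\times S)$-module via $(u,s).v=uvs^{-1}$. It is free over both $L\times1$ and $1\times S$. The fixed points of $L\times1$ and those of $1\times L$ are pure sublattices of $M$. By the hypothesis on $\sigma$ they have the same $K$-span, so they are equal. On this sublattice $L\times1$ acts trivially and $S/L$ acts freely. Weiss' theorem, with $N=1\times L$, now gives a basis of $M$ permuted by $L\times S$.

Let $R$ be the stabiliser of a basis element. It meets $L\times1$ and $1\times S$ trivially. As $L\times1$ fixes every $(1\times L)$-orbit sum, for each $u\in L$ there is $\gamma(u)\in L$ with $(u,\gamma(u))\in R$. Hence $R$ is the graph of some $\gamma\in\Aut(L)$.

As an $\cO(L\times H)$-module, $M$ is projective relative to $L\times S$. It is therefore a summand of a direct sum of bimodules ${}_\gamma c'$, where the subscript indicates that the left action of $L$ is twisted by $\gamma$. Each ${}_\gamma c'$ has endomorphism ring $(c')^L$ and so is indecomposable. By the Krull--Schmidt theorem, $M$ is itself a direct sum of, say, $t$ such bimodules. Then $c\cong\End_{(c')^{\mathrm{op}}}(M)\cong M_t(c')$, and comparing ranks gives $t=1$. This isomorphism is the required $\Phi$.
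\end{proof}

\section{Definition of $B(c,\eps)$}\label{sec:def}

For the rest of the article $l=2$ and $n\in\N$ is fixed. Congruences modulo $4$ or $8$ in $\cO$ are modulo $4\cO$ or $8\cO$.

The only non-principal $2$-block of $S_6$ consists of the character of degree $16$, which vanishes outside $A_6$. So the principal block idempotent $e$ of $\cO S_6$ lies in $\Z_2A_6$, and $A:=\cO A_6e$ is the principal block of $\cO A_6$. Set $\tilde{A}:=\cO S_6e$. The five irreducible characters of $A$ extend to $S_6$. We fix the extensions $\chi_1,\chi_9,\chi_5,\chi_{5'},\chi_{10}$ labelled by the partitions
\[
(6),\quad(2^2,1^2),\quad(2,1^4),\quad(3^2),\quad(4,1^2)
\]
respectively. Their central characters take the following values on the sums of the non-identity $A_6$-conjugacy classes of elements of $S_6$. The columns are labelled by cycle type, and the two classes of $5$-cycles give the same column.
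\[
\begin{array}{c|rrrrr|rrrrr}
&2^2&3&3^2&4\cdot2&5&2&2^3&4&3\cdot2&6\\\hline
\chi_1&45&40&40&90&72&15&15&90&120&120\\
\chi_9&5&0&0&10&-8&-5&-5&10&0&0\\
\chi_5&9&16&-8&-18&0&-9&3&-18&0&24\\
\chi_{5'}&9&-8&16&-18&0&3&-9&-18&24&0\\
\chi_{10}&-9&4&4&0&0&3&-3&0&-12&12
\end{array}
\]
The irreducible Brauer characters $\varphi_1,\varphi_4,\varphi_{4'}$ of $\tilde{A}$ restrict to those of $A$, and on $2$-regular elements
\begin{equation}\label{eq:dec}
\begin{gathered}
\chi_1=\varphi_1,\qquad\chi_5=\varphi_1+\varphi_4,\qquad\chi_{5'}=\varphi_1+\varphi_{4'},\\
\chi_9=\varphi_1+\varphi_4+\varphi_{4'},\qquad\chi_{10}=2\varphi_1+\varphi_4+\varphi_{4'}.
\end{gathered}
\end{equation}
See, for example, the appendix of~\cite{ja}. Let $T\in Z(\tilde{A})$ be the product of $e$ with the sum of the transpositions.

\begin{lem}\label{lem:T}
We have $T^{2^{n+1}}\in e+2^nA$. In particular, $T$ is a unit of $\tilde{A}$, $T^2$ is a unit of $A$ and $\tilde{A}=A\oplus AT$.
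\end{lem}

\begin{proof}
The element $T^2$ lies in $Z(A)$, and by the table each central character of $A$ sends it to the square of an odd integer. Every odd integer $a$ satisfies $a^{2^{n+1}}\equiv1$ modulo $2^{n+3}$. Hence
\[
T^{2^{n+1}}-e\in\sum_{\chi\in\Irr(A)}2^{n+3}\Z e_\chi.
\]
Since $|A_6|=8\cdot45$, each $8e_\chi$ lies in $A$.
\end{proof}

It follows that $Z(\tilde{A})=Z(A)\oplus Z(A)T$ is the centraliser of $A_6$ in $\tilde{A}$. The two summands are spanned by the even and the odd $A_6$-class sums respectively, multiplied by $e$. Set $Y:=\{\chi_1,\chi_9,\chi_5,\chi_{5'}\}$, and let $\chi\mapsto\chi^*$ be the involution of $Y$ with $\chi_1^*=\chi_9$ and $\chi_5^*=\chi_{5'}$.

\begin{lem}\label{lem:cong}
Let $\chi,\chi'\in Y$.
\begin{enumerate}
\item $\omega_\chi\equiv\omega_{\chi'}$ modulo $4$ on $Z(\tilde{A})$, whereas $\omega_\chi\not\equiv\omega_{\chi_{10}}$ modulo $4$ on $Z(A)$. All five central characters send $T$ to $3$ modulo $4$.
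\item $\omega_\chi\equiv\omega_{\chi'}$ modulo $8$ on $Z(A)$ if and only if $\chi'\in\{\chi,\chi^*\}$.
\item $\omega_{\chi^*}\equiv5\omega_\chi$ modulo $8$ on $Z(A)T$.
\end{enumerate}
\end{lem}

\begin{proof}
Inspect the table. The column $2^2$ gives all the stated non-congruences.
\end{proof}

Now let $H$ be a finite group, $c$ a block of $\cO H$, $r\in\N$ and
\[
\eps=(\eps_1,\dots,\eps_r):H\to(\Z/2^{n+1}\Z)^r
\]
a homomorphism. We write $|h|\in\F_2^r$ for $\eps(h)$ modulo $2$. This grades $\cO H$ by $\F_2^r$. The idempotent $e_c$ is supported on elements of odd order, and hence on $\ker\eps$. So $c$ and $Z(c)$ inherit the grading, and we denote their components of degree $a\in\F_2^r$ by $c_a$ and $Z(c)_a$.

\begin{defi}
We set
\[
G_\eps:=\{(s_1,\dots,s_r,h)\in S_6^r\times H\mid\sgn(s_i)=(-1)^{\eps_i(h)}\text{ for all }i\}
\]
and $B(c,\eps):=\cO G_\eps(e^{\otimes r}\otimes e_c)$.
\end{defi}

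For an $r$-tuple of integers $a$, put $T^a:=T^{a_1}\otimes\dots\otimes T^{a_r}$. Identifying $\F_2$ with $\{0,1\}$, we have
\[
B(c,\eps)=\bigoplus_{a\in\F_2^r}A^{\otimes r}T^a\otimes c_a\subseteq\tilde{A}^{\otimes r}\otimes c.
\]
The larger algebra is generated by $B(c,\eps)$ and the central units $T^a\otimes e_c$. So $Z(B(c,\eps))$ is the intersection of $B(c,\eps)$ with $Z(\tilde{A})^{\otimes r}\otimes Z(c)$, that is,
\begin{equation}\label{eq:centre}
Z(B(c,\eps))=\bigoplus_{a\in\F_2^r}Z(A)^{\otimes r}T^a\otimes Z(c)_a.
\end{equation}

\begin{prop}\label{prop:untwist}
$B(c,\eps)$ is a block of $\cO G_\eps$, and it is isomorphic modulo $2^n$ to $A^{\otimes r}\otimes c$.
\end{prop}

\begin{proof}
We work modulo $2^n$. By Lemma~\ref{lem:T}, $h\mapsto T^{\eps(h)}$ is then a well-defined homomorphism from $H$ to the central units of $\tilde{A}^{\otimes r}$. Therefore
\[
A^{\otimes r}\otimes\cO H\to\cO G_\eps e^{\otimes r},\qquad x\otimes h\mapsto xT^{\eps(h)}\otimes h
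\]
is an algebra homomorphism modulo $2^n$. It maps $A^{\otimes r}\otimes h$ bijectively onto $A^{\otimes r}T^{|h|}\otimes h$ for each $h\in H$, so it is an isomorphism. It fixes $e^{\otimes r}\otimes e_c$, because $e_c$ is supported on $\ker\eps$. This proves the second claim. The first follows, since $A^{\otimes r}\otimes c$ is a block of $\cO(A_6^r\times H)$ and so has indecomposable reduction over $k$.
\end{proof}

Note that $A_6^r\lhd G_\eps$, with quotient $H$. By Gallagher's theorem and its analogue for Brauer characters~\cite[Corollary 8.20]{na}, the irreducible ordinary and Brauer characters of $B(c,\eps)$ are, without repetition, the restrictions to $G_\eps$ of
\begin{equation}\label{eq:chars}
x_1\otimes\dots\otimes x_r\otimes\psi\qquad\text{and}\qquad y_1\otimes\dots\otimes y_r\otimes\vartheta,
\end{equation}
where $x_i\in Y\cup\{\chi_{10}\}$, $\psi\in\Irr(c)$, $y_i\in\{\varphi_1,\varphi_4,\varphi_{4'}\}$ and $\vartheta\in\IBr(c)$.

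\section{The centre of $B(c,\eps)$}\label{sec:centres}

We begin with a familiar observation of Minkowski.

\begin{lem}\label{lem:mink}
An automorphism of finite order of an $\cO$-lattice that is congruent to the identity modulo $4$ is the identity.
\end{lem}

\begin{proof}
Its eigenvalues are roots of unity $\zeta$ with $(\zeta-1)/4$ integral over $\cO$. If $\zeta\neq1$, then $\zeta-1$ divides $2$. So all eigenvalues are $1$.
\end{proof}

A \emph{binary linear code} of length $r$ is a subspace $\cC\leq\F_2^r$. Two codes are \emph{equivalent} if they differ by a permutation of the coordinates. Let $H=(\Z/2^{n+1}\Z)^r$. For each $\cC$, choose an endomorphism $\eps$ of $H$ whose reduction modulo $2$ has image $\cC^\perp$, the orthogonal space for the standard dot product, and set
\[
B_{\cC}:=B(\cO H,\eps).
\]

\begin{prop}\label{prop:codes}
If $\cC,\cC'\leq\F_2^r$ and $Z(B_{\cC})\cong Z(B_{\cC'})$, then $\cC$ and $\cC'$ are equivalent.
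\end{prop}

\begin{proof}
By (\ref{eq:centre}), $Z:=Z(B_{\cC})$ is spanned by the elements $z_1\otimes\dots\otimes z_r\otimes h$ with $h\in H$ and $z_i\in Z(A)T^{|h|_i}$. By (\ref{eq:chars}), the algebra homomorphisms $Z\to\cO$ are the maps
\begin{equation}\label{eq:omega}
\omega_{x,\lambda}:z_1\otimes\dots\otimes z_r\otimes h\mapsto\lambda(h)\prod_{i=1}^r\omega_{x_i}(z_i),
\end{equation}
for $x\in(Y\cup\{\chi_{10}\})^r$ and $\lambda\in\Irr(H)$. We reconstruct $\cC$ from the algebra $Z$ in three steps.

First we sort these homomorphisms into congruence classes modulo $4$. Suppose that $\omega_{x,\lambda}\equiv\omega_{x',\lambda'}$. By part (1) of Lemma~\ref{lem:cong}, $\chi_{10}$ occurs in the same positions of $x$ and $x'$. Evaluating at $T^{|h|}\otimes h$ gives $\lambda(h)\equiv\lambda'(h)$, and so $\lambda=\lambda'$ by Lemma~\ref{lem:mink}. Conversely, for fixed $\lambda$, all the $\omega_{x,\lambda}$ with $x\in X:=Y^r$ are congruent. The classes of size $4^r$ are therefore precisely the sets $\{\omega_{x,\lambda}\mid x\in X\}$. Choose any one of them and identify it with $X$.

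Next we recover the coordinates on $X$. Let $R\subseteq\cO^X$ be the image of $Z$ under evaluation, and let $V\subseteq k^X$ be the image of
\[
\{f\in\cO^X\mid8f\in R\}.
\]
Let $U\subseteq\cO^X=(\cO^Y)^{\otimes r}$ be spanned by the functions that depend on a single coordinate. Since the constants are a direct summand of $\cO^Y$, $U$ is a direct summand of $\cO^X$. We claim that $V$ is the image $\overline{U}$ of $U$ in $k^X$. As $8e_\chi\in Z(A)$ for all $\chi\in\Irr(A)$, we have $8U\subseteq R$, and so $\overline{U}\subseteq V$. Each factor $\omega_{x_i}(z_i)$ in (\ref{eq:omega}) is constant modulo $4$ on $X$, so expanding the product gives $R\subseteq U+16\cO^X$. Thus $8f\in R$ implies $f\in U+2\cO^X$, which proves the claim.

A function $f\in V$ with values in $\F_2$ can be written as $f(x)=\sum_if_i(x_i)$, with $f_i:Y\to\F_2$. The average of $(-1)^f$ over $X$ is the product of the averages of the $(-1)^{f_i}$ over $Y$. Such a factor is $\pm1$ if $f_i$ is constant, and is $0$ or $\pm1/2$ otherwise. Hence $f$ is supported on exactly a quarter of $X$ if and only if it is the indicator function of one of the sets
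\[
X_{i,\chi}:=\{x\in X\mid x_i=\chi\}\qquad(1\leq i\leq r,\ \chi\in Y).
\]
Two distinct sets of this form are disjoint exactly when they have the same index $i$. So $Z$ determines the $r$ coordinate partitions of $X$, up to their order. Consequently, up to one permutation of the coordinates, it determines the map $v:X\times X\to\F_2^r$, where $v(x,x')$ records the positions in which $x$ and $x'$ differ.

Finally we use congruences modulo $8$. Let $x,x'\in X$. By part (2) of Lemma~\ref{lem:cong}, $\omega_{x,\lambda}$ and $\omega_{x',\lambda}$ can be congruent only if $x_i'\in\{x_i,x_i^*\}$ for all $i$. When this holds, parts (2) and (3) give
\[
\omega_{x',\lambda}\equiv5^{\,|h|\cdot v(x,x')}\,\omega_{x,\lambda}\pmod 8\qquad\text{on }Z(A)^{\otimes r}T^{|h|}\otimes h.
\]
As $\omega_{x,\lambda}(T^{|h|}\otimes h)$ is a unit, the two are congruent if and only if $v(x,x')$ is orthogonal to every $|h|$, that is, if and only if $v(x,x')\in\cC$. Therefore
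\[
\cC=\{v(x,x')\mid x,x'\in X,\ \omega_{x,\lambda}\equiv\omega_{x',\lambda}\bmod 8\}.\qedhere
\]
\end{proof}

We now take $r=1$ and allow $H$ to be non-abelian. Write $\sgn_\eps$ for the linear character $h\mapsto(-1)^{\eps(h)}$ of $H$. Multiplication by $\sgn_\eps$ preserves $\Irr(c)$.

\begin{prop}\label{prop:descent}
Let $H$ be a finite solvable group, $\eps:H\to\Z/2^{n+1}\Z$ a homomorphism and $c,c'$ blocks of $\cO H$. If $B(c,\eps)$ and $B(c',\eps)$ are Morita equivalent, then there is a Morita equivalence between $c$ and $c'$ whose bijection of characters $\sigma$ satisfies
\[
\sigma(\sgn_\eps\psi)=\sgn_\eps\sigma(\psi)\qquad\text{for all }\psi\in\Irr(c).
\]
\end{prop}

\begin{proof}
Set $B:=B(c,\eps)$ and $B':=B(c',\eps)$. Call an irreducible Brauer character \emph{liftable} if it is the reduction of an ordinary character. By the Fong--Swan theorem~\cite[Theorem 10.1]{na}, every $\vartheta\in\IBr(c)$ is liftable. So, by (\ref{eq:dec}) and (\ref{eq:chars}), the liftable members of $\IBr(B)$ are exactly the $\varphi_1\otimes\vartheta$. Counted with multiplicity, the proportion of the Brauer constituents of $\chi\otimes\psi$ that are liftable is $1$ for $\chi=\chi_1$, $1/3$ for $\chi=\chi_9$ and $1/2$ otherwise. The same holds for $B'$. A Morita equivalence preserves these proportions, so it sends
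\[
\chi_1\otimes\psi\mapsto\chi_1\otimes\sigma(\psi)\qquad\text{and}\qquad\chi_9\otimes\psi\mapsto\chi_9\otimes\tau(\psi),
\]
for some bijections $\sigma,\tau:\Irr(c)\to\Irr(c')$. The projection $G_\eps\to H$ identifies $c$ with the quotient order of $B$ belonging to the characters $\chi_1\otimes\psi$, and similarly for $c'$. By the remarks opening \S\ref{sec:prelim}, $\sigma$ is induced by a Morita equivalence between $c$ and $c'$.

Let $\pi_1,\pi_9:Z(B)\to Z(c)$ be the restrictions of $\omega_{\chi_1}\otimes1$ and $\omega_{\chi_9}\otimes1$. They are surjective by (\ref{eq:centre}), since $T$ is a unit. Let $\eta$ be the automorphism of $Z(c)$ acting as $(-1)^a$ on $Z(c)_a$. Its $K$-linear extension sends $e_\psi$ to $e_{\sgn_\eps\psi}$. The map $3-2\eta$ acts as $1$ on $Z(c)_0$ and as $5$ on $Z(c)_1$, so Lemma~\ref{lem:cong} gives
\[
\pi_9\equiv(3-2\eta)\pi_1\pmod 8.
\]
Define $\pi_1',\pi_9',\eta'$ in the same way for $B'$.

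Let $\iota:Z(B)\to Z(B')$ be the isomorphism given by the equivalence. Let $\alpha,\beta:K\otimes Z(c)\to K\otimes Z(c')$ be the isomorphisms given by $\sigma,\tau$. Then $\pi_1'\iota=\alpha\pi_1$ and $\pi_9'\iota=\beta\pi_9$. In particular, both $\alpha$ and $\beta$ map $Z(c)$ onto $Z(c')$. Combining these identities with the congruence above and the surjectivity of $\pi_1$, we get
\begin{equation}\label{eq:glue}
\beta(3-2\eta)\equiv(3-2\eta')\alpha\pmod 8.
\end{equation}
Modulo $4$ this reads $\beta\equiv\alpha$. Every algebra automorphism of $Z(c)$ has finite order, being determined by a permutation of $\Irr(c)$. So $\beta=\alpha$ by Lemma~\ref{lem:mink}. Now (\ref{eq:glue}) gives $\alpha\eta\equiv\eta'\alpha$ modulo $4$, and a second application of Lemma~\ref{lem:mink} gives $\alpha\eta=\eta'\alpha$, as required.
\end{proof}

\section{Arbitrarily close blocks that are not Morita equivalent}\label{sec:main}

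In view of Propositions~\ref{prop:untwist} and~\ref{prop:descent}, we want a block of a solvable group that is isomorphic to its Galois conjugates, but not in a way that respects $\sgn_\eps$. We take a product of groups modelled on those of~\cite{li,el}. Galois conjugation will permute the factors cyclically, and $\eps$ will single out one of them.

Fix $m\geq2$ and set $q:=2^m-1$. By Dirichlet's theorem there are distinct primes $p_1,p_2\equiv1$ modulo $q$. For $a=1,2$, let $P_a:=(\F_{p_a},+)$ and choose $\lambda_a\in\F_{p_a}^\times$ of order $q$. Let
\[
Q:=\langle x,y,z\mid x^q=y^q=z^q=1,\ [x,y]=z,\ [x,z]=[y,z]=1\rangle
\]
be the Heisenberg group of order $q^3$. We let $x$ act on $P_1\times P_2$ as multiplication by $(\lambda_1,1)$ and $y$ as multiplication by $(1,\lambda_2)$, and form the group of odd order
\[
E:=(P_1\times P_2)\rtimes Q.
\]
Then $E/\langle z\rangle=F_1\times F_2$, where $F_a=P_a\rtimes\langle\lambda_a\rangle$ acts on $\F_{p_a}$ by affine maps.

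Let $L_a$ be the group of functions $\F_{p_a}\to\Z/4\Z$ whose values sum to zero. As $p_a$ is odd, $L_a$ is an $F_a$-stable complement to the constant functions. Hence $F_a$ acts faithfully on $L_a$ and $C_{L_a}(P_a)=1$. Let a generator of $C:=\Z/2^{n+1}\Z$ act on $L_1\times L_2$ by inversion, and set
\[
H_0:=(L_1\times L_2)\rtimes(E\times C),\qquad H:=\prod_{i\in\Z/m\Z}H_0.
\]
The copy in the $i$th factor of an element or subgroup $U$ of $H_0$ is denoted by $U[i]$. We put $L:=(L_1\times L_2)^m$, $P:=(P_1\times P_2)^m$ and $Z:=\langle z\rangle^m\leq Z(H)$. Then
\begin{equation}\label{eq:cent}
C_H(L)=L\times Z\times(2C)^m,\qquad W:=H/C_H(L)\cong(F_1\times F_2\times C_2)^m,
\end{equation}
and we regard $W$ as a subgroup of $\Aut(L)$.

\begin{defi}
Let $\eps:H\to C$ be the projection onto $C[0]$. Fix a faithful $\varphi\in\Irr(\langle z\rangle)$. For $j\in\Z/m\Z$, define $\theta_j\in\Irr(Z)$ by $\theta_j(z[i])=\varphi(z)^{2^{i+j}}$, and set $c(j):=\cO He_{\theta_j}$.
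\end{defi}

Part (2) of the next lemma is proved in the same way as~\cite[Lemma 4.2]{li}.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item Every element of $c(j)^L$ is congruent to a scalar modulo $J(c(j))$. In particular, $c(j)^L$ is local and $c(j)$ is a block.
\item The reduction of $\psi\in\Irr(H)$ is an irreducible Brauer character if and only if $L\leq\ker\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $L$ is a normal $2$-subgroup, the kernel of $\cO H\to k(H/L)$ lies in $J(\cO H)$. This kernel contains the sum of any even number of elements from one coset of $L$. Hence $(\cO H)^L\subseteq\cO C_H(L)+J(\cO H)$. By (\ref{eq:cent}), $C_H(L)$ is the product of $Z$ and a normal $2$-subgroup of $H$. The claim follows.

(2) The group $H/L$ is the direct product of a group of odd order and an abelian $2$-group, so its irreducible characters reduce irreducibly. Suppose instead that some $L_a[i]$ is not contained in $\ker\psi$. The subgroup $(L_a\rtimes P_a)[i]$ is a Frobenius group and is normal in $H$. By Clifford's theorem, every constituent of the restriction of $\psi$ to it is induced from $L_a[i]$. So $\psi$ restricts to a multiple of the regular character of $P_a[i]$. However, the image of $P_a[i]$ is normal in $H/L$, so on a simple $kH$-module $P_a[i]$ either acts trivially or has no non-zero fixed points. The reduction of $\psi$ is therefore reducible.
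\end{proof}

\begin{prop}\label{prop:ME}
If $B(c(0),\eps)$ is Morita equivalent to $B(c(j),\eps)$, then $j=0$ in $\Z/m\Z$.
\end{prop}

\begin{proof}
Set $c:=c(0)$ and $c':=c(j)$, both of rank $[H:Z]$. Proposition~\ref{prop:descent} provides a Morita equivalence between them whose bijection $\sigma$ commutes with multiplication by $\sgn_\eps$. By Lemma~\ref{lem:local}, Proposition~\ref{prop:weiss} applies. Thus $\sigma$ is induced by an isomorphism $\Phi:c\to c'$ that extends some $\gamma\in\Aut(L)$.

Let $h\in H$ induce $\beta\in W$, and put $\beta':=\gamma\beta\gamma^{-1}$ and $w:=\Phi(he_c)$. Then $\beta'(u)wu^{-1}=w$ for all $u\in L$. So $w$ is a linear combination of orbit sums for the action $u.g=\beta'(u)gu^{-1}$ of $L$ on $H$. As in Lemma~\ref{lem:local}, the sum over an orbit of length greater than one lies in $J(\cO H)$. Since $w$ is a unit of $c'$, the action has a fixed point $h'$. In other words, $h'$ induces $\beta'$ on $L$. This shows that $\gamma$ normalises $W$. Moreover, for any $h'$ inducing $\beta'$, the element $h'^{-1}w$ is a unit of $(c')^L$. Therefore
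\begin{equation}\label{eq:scalar}
\Phi(he_c)\in\cO^\times h'e_{c'}+J(c').
\end{equation}

We identify $P$ with its image in $W$. The group $Q^m$ acts on the factors of $P_a^m$ by distinct characters, so the normal subgroups of $W$ of order $p_a$ are precisely the $P_a[i]$. Conjugation by $\gamma$ permutes these. Say it takes $P_1[0]$ to $P_1[s]$ and $P_2[0]$ to $P_2[t]$. The $\gamma$-conjugate of the image of $x[0]$ then has odd order, acts on $P_1[s]$ as $\lambda_1$ and centralises all the other $P_a[i]$. As $P$ is self-centralising in $(F_1\times F_2)^m$, for $h=x[0]$ we may take $h'$ to be some $x'\in x[s]P$. Similarly, for $h=y[0]$ we may take some $y'\in y[t]P$.

The images of $x[0]$ and $y[0]$ commute in $W$, so $[x',y']\in E^m\cap C_H(L)=Z$. Calculating modulo $P$ gives $[x',y']=[x[s],y[t]]$. Applying $\Phi$ to $z[0]=[x[0],y[0]]$ and using (\ref{eq:scalar}), we find that $\varphi(z)$ and $\theta_j([x[s],y[t]])$ have the same image in $k$. They are roots of unity of odd order, so they are equal. Since $\varphi(z)\neq1$, it follows that $s=t$ and $\varphi(z)=\varphi(z)^{2^{s+j}}$. The order of $2$ modulo $q$ is $m$, so $s+j=0$ in $\Z/m\Z$.

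It remains to show that $s=0$. We have $L=L_1[0]\times C_L(P_1[0])$. Choose $\mu\in\Irr(L)$ of order $4$ and trivial on the second factor, and choose $\psi\in\Irr(c,\mu)$. If $\sgn_\eps(h)=-1$, then some odd power of $h$ inverts $L_1[0]$, and so $h$ does not fix $\mu$. Hence $\psi$ is induced from $\ker(\sgn_\eps)$ and $\sgn_\eps\psi=\psi$. It follows that $\sgn_\eps\sigma(\psi)=\sigma(\psi)$, so $\sigma(\psi)$ vanishes on a generator of $C[0]$.

On the other hand, $\sigma(\psi)$ lies over $\mu\circ\gamma^{-1}$, which is trivial on $C_L(P_1[s])$. If $s\neq0$, this centraliser contains the normal subgroup $(L_1\times L_2)[0]$, which therefore lies in the kernel of $\sigma(\psi)$. Modulo this subgroup $C[0]$ is central, so $\sigma(\psi)$ vanishes nowhere on $C[0]$. This contradiction shows that $s=0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $l=2$ and $n\in\N$.
\begin{enumerate}
\item For every $r\in\N$ there is a family of principal blocks with defect group $(D_8\times C_{2^{n+1}})^r$, indexed by the equivalence classes of binary linear codes of length $r$, whose members are isomorphic modulo $2^n$ but have pairwise non-isomorphic centres over $\cO$.
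\item For every $m\in\N$ there is a block $b$ with $\omf(b)=m$ that is isomorphic modulo $2^n$ to $b^{(2^j)}$ for all $j$. In particular, $\mf(\overline{b})=1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Take the blocks $B_{\cC}$, with $\cC$ running over representatives of the classes of codes. They are principal by (\ref{eq:chars}). A Sylow $2$-subgroup of $S_6$ is the direct product of a subgroup $D_8\leq A_6$ and the group generated by a transposition. Hence each of the relevant groups $G_\eps$ has Sylow $2$-subgroups isomorphic to $D_8^r\times C_{2^{n+1}}^r$. By Proposition~\ref{prop:untwist}, every $B_{\cC}$ is isomorphic modulo $2^n$ to $(A\otimes\cO C_{2^{n+1}})^{\otimes r}$. Their centres are distinguished by Proposition~\ref{prop:codes}.

(2) For $m=1$ take any principal block. For $m\geq2$ take $b:=B(c(0),\eps)$. Squaring coefficients fixes the image of $e$ over $k$ and sends that of $e_{\theta_j}$ to that of $e_{\theta_{j+1}}$. So $b^{(2^j)}=B(c(j),\eps)$, and Proposition~\ref{prop:ME} gives $\omf(b)=m$. A cyclic permutation of the factors of $H$ induces an isomorphism $c(j)\cong c(0)$. By Proposition~\ref{prop:untwist}, every $b^{(2^j)}$ is therefore isomorphic modulo $2^n$ to $A\otimes c(0)$.
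\end{proof}

\begin{thebibliography}{99}

\bibitem{bk} D.~Benson and R.~Kessar, \emph{Blocks inequivalent to their Frobenius twists}, J. Algebra \textbf{315} (2007), 588--599.

\bibitem{da} E.~C.~Dade, \emph{Block extensions}, Illinois J. Math. \textbf{17} (1973), 198--272.

\bibitem{eel} C.~W.~Eaton, F.~Eisele and M.~Livesey, \emph{Donovan's conjecture, blocks with abelian defect groups and discrete valuation rings}, Math. Z. \textbf{295} (2020), 249--264.

\bibitem{ei12} F.~Eisele, \emph{$p$-adic lifting problems and derived equivalences}, J. Algebra \textbf{356} (2012), 90--114.

\bibitem{ei16} F.~Eisele, \emph{Blocks with a generalized quaternion defect group and three simple modules over a $2$-adic ring}, arXiv:1506.05159.

\bibitem{el} F.~Eisele and M.~Livesey, \emph{Arbitrarily large Morita Frobenius numbers}, arXiv:2006.13837.

\bibitem{gmr} D.~Garc\'ia-Lucas, L.~Margolis and \'A.~del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. \textbf{783} (2022), 269--274.

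\bibitem{ggln} G.~Glauberman, R.~Guralnick, J.~Lynd and G.~Navarro, \emph{Centers of Sylow subgroups and automorphisms}, Israel J. Math. \textbf{240} (2020), 253--266.

\bibitem{hi} D.~G.~Higman, \emph{On isomorphisms of orders}, Michigan Math. J. \textbf{6} (1959).

\bibitem{hkl} T.~Holm, R.~Kessar and M.~Linckelmann, \emph{Blocks with a quaternion defect group over a $2$-adic ring: the case $\tilde{A}_4$}, arXiv:math/0512125.

\bibitem{ja} G.~D.~James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Mathematics 682, Springer, 1978.

\bibitem{ke} R.~Kessar, \emph{A remark on Donovan's conjecture}, Arch. Math. (Basel) \textbf{82} (2004), 391--394.

\bibitem{kk} S.~Koshitani and B.~K\"ulshammer, \emph{A splitting theorem for blocks}, Osaka J. Math. \textbf{33} (1996), 343--346.

\bibitem{li} M.~Livesey, \emph{Arbitrarily large $\cO$-Morita Frobenius numbers}, arXiv:1908.06680.

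\bibitem{msz} J.~W.~MacQuarrie, P.~Symonds and P.~Zalesskii, \emph{Infinitely generated pseudocompact modules for finite groups and Weiss' Theorem}, Adv. Math. \textbf{361} (2020); arXiv:1803.01740.

\bibitem{ms} L.~Margolis and T.~Sakurai, \emph{Where isomorphisms of group algebras fail to lift}, preprint, 2025.

\bibitem{na} G.~Navarro, \emph{Characters and blocks of finite groups}, Cambridge University Press, 1998.

\bibitem{oai1} OpenAI, \emph{Donovan's conjecture over algebraically closed fields}, preprint, 2026, github.com/openai/math.

\bibitem{oai2} OpenAI, \emph{Integral Donovan finiteness over Witt vectors}, preprint, 2026, github.com/openai/math.

\bibitem{we} A.~Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. (2) \textbf{127} (1988), 317--332.

\end{thebibliography}

\end{document}
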